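\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,hyperref}

\newcommand{\lge}{\langle}
\newcommand{\rge}{\rangle}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathsf A}
\newcommand{\E}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Rep}{\operatorname{Rep}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Growth of quiver moduli along root strings]{Growth of the cohomology of quiver moduli along root strings and the conjecture of Douglas}
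\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Douglas that the Euler characteristics of Kronecker moduli spaces grow exponentially at a rate which is a continuous function of the slope. More generally, for every connected acyclic quiver other than a star, we show that the total intersection cohomology of the moduli spaces has a growth rate in each direction interior to the fundamental region, and that this rate is H\"older continuous. For Kronecker quivers the rate at every rational slope is the logarithm of an algebraic number.
\end{abstract}

\maketitle

\section{Introduction}

Moduli spaces of quiver representations come in families indexed by the root strings $d+n\delta$, and it is natural to ask how their cohomology behaves for large $n$. Zveryk \cite{Zve} showed that, for symmetric quivers and for quiver varieties, each fixed Betti number stabilizes when $\delta$ pairs negatively with the simple roots. The stable values count tautological classes; see \cite{DH} for tautological generation on arbitrary quiver varieties. These results concern a fixed degree, while the dimension of the moduli space grows quadratically. In this paper we determine how the whole cohomology grows for acyclic quivers.

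The basic case is the Kronecker quiver $K_m$, with $m\ge3$ arrows $1\to2$. Let $\Omega(a,b)$ be the total dimension of the intersection cohomology of its moduli space of dimension vector $(a,b)$. For coprime $a,b$ this is the Euler characteristic of a smooth projective variety. Douglas conjectured that, for large coprime $a,b$, the number $\frac1a\log\Omega(a,b)$ is asymptotically a continuous function of $b/a$; see \cite{Rei08} and \cite[Section 6]{Wei13a}. Weist proved exponential lower and upper bounds and computed the case $b=a+1$ \cite{Wei13a,Wei13b}. The diagonal was computed by Reineke \cite{Rei11}, and other individual rational slopes were studied in \cite{GLMMN,CS,Mai}. To our knowledge, neither the existence of the limit at an irrational slope nor its continuity at any interior point was known.

Our first result, proved in Section \ref{s:kron}, is the following.

\begin{theorem}\label{t:douglas}
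Let $m\ge3$ and $m_\pm=\frac12(m\pm\sqrt{m^2-4})$. There is a continuous function $f$ on $[m_-,m_+]$ with the following properties.
\begin{itemize}
\item[(i)] As $a\to\infty$, uniformly in the integers $b$ with $m_-<b/a<m_+$,
\[
\frac{\log\Omega(a,b)}{a}-f\Big(\frac ba\Big)\longrightarrow0 .
\]
\item[(ii)] The function $f$ vanishes at $m_\pm$. Between them it is positive and locally H\"older continuous with exponent $1/2$.
\item[(iii)] Each number $e^{af(b/a)}$ is algebraic. For coprime $a,b$ it is the inverse radius of convergence of a series determined by the explicit system \eqref{eq:system}.
\end{itemize}
\end{theorem}

Part (iii) implies that $f$ is not given by the closed formula that has been proposed for it (Corollary \ref{c:formula}).

For a general acyclic quiver $Q$, let $\Omega(d)$ be the total dimension of the intersection cohomology for a generic stability parameter close to the canonical one, or zero if there is no stable representation. This is the largest value over all generic parameters (Corollary \ref{c:mono}). We consider vectors $\delta\in\R_{>0}^{Q_0}$ such that, for the Cartan form,
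\begin{equation}\label{eq:star}
(\delta,e_i)\le0\ \text{ for all } i\in Q_0,\quad\text{with strict inequality unless $i$ is a sink.}\tag{$\ast$}
\end{equation}
This includes the interior of the fundamental region. By a {\bfseries star} we mean a tree in which one vertex lies on every edge. Multiple edges count as cycles, so $K_m$ is not a star.

\begin{theorem}\label{t:main}
Let $Q$ be a connected acyclic quiver whose underlying graph is not a star. There are an open cone $\mathcal C$ containing every vector that satisfies \eqref{eq:star}, and a function $S:\mathcal C\to\R_{>0}$, homogeneous of degree one and locally H\"older continuous with exponent $1/2$, such that
\[
\log\Omega(d)=S(d)+o(|d|),\qquad \log\Omega(d)\le S(d)+O(\log|d|),
\]
uniformly for $d/|d|$ in compact subsets of $\mathcal C$. In particular, $\frac1n\log\Omega(d+n\delta)\to S(\delta)$ for every $d$ and every dimension vector $\delta\in\mathcal C$.
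\end{theorem}

The difficulty is that stable representations of different slopes cannot be glued, so the usual superadditivity argument is not available. Wall-crossing does allow gluing when two dimension vectors are nearly orthogonal for the antisymmetrized Euler form. If this form has rank at least four, the allowed directions behave like a contact distribution, and a short polygon of allowed moves reaches every nearby direction. This is the source of the exponent $1/2$. For $K_m$ the form has rank two, but on a double cover of $K_m$ it has rank four.

In Section 2, we collect the results on quiver moduli and Donaldson--Thomas invariants that we use.

In Section 3, we derive two inequalities from the positivity of wall-crossing. In Section 4, we turn them into properties of a growth rate that depends on the stability parameter.

In Section 5, we construct the polygon and prove Theorem \ref{t:main} for indivisible dimension vectors. Section 6 removes this restriction.

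In Section 7, we treat the Kronecker quivers.

\section{Quiver Moduli and Donaldson--Thomas Invariants}

Let $Q=(Q_0,Q_1)$ be a finite quiver. Its {\bfseries Euler form}, {\bfseries Cartan form} and {\bfseries skew form} on $\R^{Q_0}$ are
\[
\lge d,e\rge=\sum_id_ie_i-\sum_{i\to j}d_ie_j,\qquad (d,e)=\lge d,e\rge+\lge e,d\rge,\qquad \{d,e\}=\lge d,e\rge-\lge e,d\rge .
\]
From now on $e_i$ denotes the basis vector at the vertex $i$. We put $|d|=\sum|d_i|$ and give linear functionals the dual norm. We write $d^\perp$ for the space of functionals vanishing on $d$, and $\theta^\perp$ for the kernel of a functional $\theta$.

\subsection{Stability}
Let $d$ be a nonzero dimension vector and $\theta\in d^\perp$. A representation of dimension $d$ is {\bfseries $\theta$-semistable} if $\theta(\dim W)\le0$ for all proper nonzero subrepresentations $W$. It is {\bfseries $\theta$-stable} if these inequalities are strict. Let $R_d^\theta(Q)$ be the moduli space of semistable representations. We set
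\[
\Omega(d,\theta)=\begin{cases}\dim IH_c^\bullet(R_d^\theta(Q),\Q)&\text{if a $\theta$-stable representation of dimension $d$ exists,}\\0&\text{otherwise.}\end{cases}
\]
The {\bfseries canonical} stability parameter of Schofield \cite{Sch} is $d^\flat:=\{d,\cdot\}$.

\begin{definition}
A parameter $\theta\in d^\perp$ is {\bfseries $d$-generic} if every dimension vector $e\le d$ with $\theta(e)=0$ is proportional to $d$. We write $\Omega(d)$ for the maximum of $\Omega(d,\theta)$ over $d$-generic $\theta$.
\end{definition}

The $d$-generic parameters form the complement of finitely many hyperplanes in $d^\perp$, and $\Omega(d,\cdot)$ is constant on each chamber.

\subsection{Kirwan surjectivity}
Let $Q$ be acyclic, $d$ indivisible and $\theta$ generic. If $R_d^\theta(Q)$ is nonempty, it is smooth and projective of dimension $D=1-\lge d,d\rge$ \cite{Rei08}. Its cohomology is a quotient of $H^\bullet_{\GL_d/\mathbb G_m}(\mathrm{pt})$ \cite{Kir}. Hence $\Omega(d,\theta)$ is its Euler characteristic, and its Betti numbers are bounded by the coefficients of $(1-q)\prod_k(1-q^k)^{-|Q_0|}$. This is the stable series of \cite{Zve}. Summing up to degree $D$ gives the number of $|Q_0|$-colored partitions of $D$, so
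\begin{equation}\label{eq:kirwan}
\log\Omega(d)\le\pi\sqrt{\tfrac23|Q_0|\,D}=O(|d|).
\end{equation}

\subsection{Harder--Narasimhan factorization}
Consider the algebra of formal series in monomials $x^d$, with $x^dx^e=q^{\{d,e\}/2}x^{d+e}$. For any functional $\theta$ put
\[
\A^\theta=\sum_{\theta(d)=0}q^{\lge d,d\rge/2}\,\frac{|\Rep_d(Q)^{\theta\text{-ss}}(\F_q)|}{|\GL_d(\F_q)|}\,x^d .
\]
The coefficients are rational functions of $q^{1/2}$. For one vertex with no loop or one loop, $\A^0$ is respectively
\[
\E_0(x)=\prod_{j\ge0}(1+q^{-j-1/2}x),\qquad \E_1(x)=\prod_{j\ge0}(1-q^{-j}x)^{-1}.
\]

The representations counted by $\A^\theta$ form an abelian category. A second functional $\psi$ defines a slope $\psi(d)/|d|$ on it, and Harder--Narasimhan filtrations give \cite{Rei03}
\begin{equation}\label{eq:HN}
\A^\theta=\prod_\mu\A_\mu,
\end{equation}
with the slopes $\mu$ decreasing from left to right. A factorization into series with constant term $1$, each supported on one slope and taken in this order, is unique. In any bounded range of dimension vectors, $\A_\mu$ agrees with $\A^{\theta+s(\psi-\mu|\cdot|)}$ for small $s>0$.

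\begin{theorem}[\cite{MR}, {\cite[Theorem A]{DMe}}]\label{t:MR}
Let $Q$ be any quiver, and suppose that the skew form vanishes on the dimension vectors in $\theta^\perp$. Then $\A^\theta$ is a product of commuting factors $\E_\epsilon(q^jx^d)$ with $\epsilon\in\{0,1\}$ and $j\in\Z$. Exactly $\Omega(d,\theta)$ of the factors have a given $d$.
\end{theorem}

The factors are unique, by induction on $|d|$.

\subsection{Coverings}
Assign an integer $n_\alpha$ to each arrow and fix $l\ge1$. The associated {\bfseries cyclic cover} $P$ has vertex set $Q_0\times\Z/l$ and arrows $(i,s)\to(j,s+n_\alpha)$ for $\alpha:i\to j$. Let $\pi:\R^{P_0}\to\R^{Q_0}$ be summation over the fibers. A vector or functional on $P$ is {\bfseries invariant} if it is fixed by $\Z/l$. Let $\tilde\delta$ be the invariant vector with $\pi\tilde\delta=\delta$, and let $\tilde\theta=\theta\circ\pi$. Then $\tilde\delta^{\,\flat}=\frac1l\,\delta^\flat\circ\pi$, and $\tilde\delta$ satisfies \eqref{eq:star} if $\delta$ does.

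The following is a form of Weist's localization \cite{Wei13a}.

\begin{lemma}\label{l:cover}
Let $Q$ be acyclic, $d$ indivisible and $\theta$ $d$-generic. Then $\tilde\theta$ is $e$-generic for every $e$ with $\pi e=d$, and
\[
l\,\Omega_Q(d,\theta)=\sum_{\pi e=d}\Omega_P(e,\tilde\theta).
\]
\end{lemma}
\begin{proof}
If $0<e'<e$, then $0<\pi e'<d$, so $\tilde\theta(e')\ne0$. Let $\C^*$ scale the arrows with weights $n_\alpha$. The space $R^\theta_d(Q)$ and its subvariety fixed by the $l$-th roots of unity have the same $\C^*$-fixed points, hence the same Euler characteristic. A stable representation in this subvariety has a $\Z/l$-grading, unique up to shift, making it a representation of $P$. By uniqueness of Harder--Narasimhan filtrations, semistability on $P$ and on $Q$ agree. So the disjoint union of the $R_e^{\tilde\theta}(P)$ maps $l$-to-one onto the subvariety.
\end{proof}

\section{Wall-Crossing Inequalities}

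Positivity of wall-crossing is well known \cite{GHKK}. The auxiliary quiver used below comes from \cite{MPS,DMa}, and the lines $\theta+\R d^\flat$ are the attractor flow lines of \cite{Den,AB}. We prove the precise statements that we need.

Suppose that $\Lambda=\theta_0^\perp\cap\Z^{Q_0}$ has rank two and that the skew form is nonzero on it. For a dimension vector $\gamma\in\Lambda$ and small $s>0$, the parameters $\theta_0\pm s\gamma^\flat$ are $\gamma$-generic. Put $\Omega_\pm(\gamma)=\Omega(\gamma,\theta_0\pm s\gamma^\flat)$.

\begin{proposition}\label{p:wall}
For every dimension vector $\Gamma\in\Lambda$ we have $\Omega_+(\Gamma)\ge\Omega_-(\Gamma)$. If $\Gamma=e+kd$, where $k\ge1$ and $d,e\in\Lambda$ are dimension vectors with $N=|\{d,e\}|>0$, then
\[
\Omega_+(\Gamma)\ge\Omega_-(e)\binom{N\,\Omega_-(d)}{k}.
\]
\end{proposition}
\begin{proof}
We work modulo the monomials $x^\gamma$ with $\gamma\not\le\Gamma$. The two orderings of the rays of dimension vectors in $\Lambda$ come from opposite slope functions. So \eqref{eq:HN} gives two factorizations over the rays $\ell$,
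\[
\A^{\theta_0}=\prod_\ell\A_\ell^-=\prod_\ell\A_\ell^+,
\]
where $\A^\pm_\ell$ counts the representations of dimension $\gamma\in\ell$ that are semistable for $\theta_0\pm s\gamma^\flat$. In the first product, the ray of $\gamma$ precedes that of $\gamma'$ when $\{\gamma,\gamma'\}>0$. By Theorem \ref{t:MR}, this product has the form
\[
\prod_{a=1}^M\E_{\epsilon_a}(q^{j_a}x^{\gamma_a}),\qquad\{\gamma_a,\gamma_b\}\ge0\ \text{ for }a<b,
\]
and each $\gamma\le\Gamma$ in $\Lambda$ occurs $\Omega_-(\gamma)$ times among the $\gamma_a$.

Let $Q'$ have vertices $1,\dots,M$, with $\epsilon_a$ loops at $a$ and $\{\gamma_a,\gamma_b\}$ arrows $b\to a$ for $a<b$. The map $p(n)=\sum n_a\gamma_a$ preserves skew forms, so $x^n\mapsto q^{\sum j_an_a}x^{p(n)}$ is an algebra homomorphism. Filtering a representation by initial segments of the vertex set gives $\A^0(Q')=\prod_a\E_{\epsilon_a}(x^{e_a})$, and this maps to $\A^{\theta_0}$.

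Factor $\A^0(Q')$ according to the second ordering of the rays of the vectors $p(n)$. By uniqueness, the factors map to the $\A^+_\ell$. The factor over the ray of $\Gamma$ is $\A^{\theta'}(Q')$ with $\theta'=\Gamma^\flat\circ p$, and Theorem \ref{t:MR} applies to it. Comparing factors, we obtain
\[
\Omega_+(\Gamma)=\sum_{p(n)=\Gamma}\Omega_{Q'}(n,\theta').
\]
All terms are nonnegative, and the vectors $n=e_a$ contribute $\Omega_-(\Gamma)$.

For the second inequality, let $n$ equal $1$ at one vertex over $e$ and $k_a$ at the vertices $a$ over $d$, where $\sum k_a=k$. Up to duality, stability says that the representation is generated by the first vertex. The moduli space is therefore a product over $a$. The $a$-th factor is $\mathrm{Gr}(k_a,N)$ if $\epsilon_a=0$. If $\epsilon_a=1$, it is the smooth scheme of length $k_a$ quotients of $\C[T]^N$. Their total Betti numbers are $\binom N{k_a}$ and $\binom{N+k_a-1}{k_a}\ge\binom N{k_a}$. Summing over the $k_a$ and over the first vertex gives the claim.
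\end{proof}

\begin{lemma}\label{l:sym}
If the skew form vanishes on the dimension vectors in $\theta_0^\perp$ and $\theta_0(d)=0$, then $\Omega(d,\theta)=\Omega(d,\theta_0)$ for all $d$-generic $\theta$ near $\theta_0$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:HN} to $\A^{\theta_0}$ with $\psi=\theta-\theta_0$, and apply Theorem \ref{t:MR} to each $\A_\mu$. All resulting factors commute, so they are the factors of $\A^{\theta_0}$.
\end{proof}

Call $\theta\in d^\perp$ {\bfseries very general} if $\theta^\perp\cap\Z^{Q_0}$ has rank one and $(\theta+sd^\flat)^\perp\cap\Z^{Q_0}$ has rank at most two for all $s\in\R$. This excludes countably many proper subspaces, so such $\theta$ are dense. When the second lattice has rank two, the skew form is nonzero on it, since otherwise $\theta$ would vanish on it too. Thus Proposition \ref{p:wall} applies at every such point of the line $\theta+\R d^\flat$.

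\begin{corollary}\label{c:mono}\
\begin{itemize}
\item[(i)] If $s>0$ and both $\theta$ and $\theta+sd^\flat$ are $d$-generic, then $\Omega(d,\theta+sd^\flat)\ge\Omega(d,\theta)$.
\item[(ii)] If $\theta$ is $d$-generic and $|\theta-d^\flat|<1/|d|$, then $\Omega(d,\theta)=\Omega(d)$.
\end{itemize}
\end{corollary}
\begin{proof}
For (i), perturb $\theta$ to be very general and apply Proposition \ref{p:wall} at the finitely many walls on the segment.

Letting $s\to\infty$ and rescaling, we see that the maximum is attained in the ball of (ii). If a wall $e^\perp$ with $e\le d$ meets this ball, then $|\{d,e\}|<1$, so $\{d,e\}=0$. By Lemma \ref{l:sym}, crossing such a wall at a general point does not change $\Omega$.
\end{proof}

\section{Growth for a Fixed Stability Parameter}\label{s:h}

In this section $Q$ is connected and acyclic, with at least two vertices. Then $\delta^\flat\ne0$ for every nonzero $\delta\ge0$ with connected support. To see this, evaluate at a source of the support, or at a neighbor if the support is one vertex.

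Let $\mathcal I$ be the set of pairs $(\delta,\theta)$ with $\delta\in\R^{Q_0}_{>0}$ and $\theta(\delta)=0$.

\begin{definition}
A {\bfseries test sequence} for $(\delta,\theta)\in\mathcal I$ consists of real numbers $t_n\to\infty$, dimension vectors $d_n$ with $d_n/t_n\to\delta$, and $d_n$-generic parameters $\theta_n\to\theta$. We let $h(\delta,\theta)$ be the infimum of
\[
\liminf_n\ t_n^{-1}\log\Omega(d_n,\theta_n)
\]
over all test sequences. We define $h'(\delta,\theta)$ in the same way, using only indivisible $d_n$.
\end{definition}

Every $\delta$ can be approximated by indivisible $d_n$ for any given $t_n\to\infty$, by choosing two coordinates to be distinct primes. Hence $h\le h'<\infty$ by \eqref{eq:kirwan}. Both functions are lower semicontinuous on $\mathcal I$, by a diagonal argument. They are positively homogeneous of degree one in $\delta$ and of degree zero in $\theta$. We may always take the $\theta_n$ very general. Corollary \ref{c:mono}(i) gives
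\begin{equation}\label{eq:flow}
h(\delta,\theta+s\delta^\flat)\ge h(\delta,\theta)\qquad(s\ge0).
\end{equation}

\begin{lemma}\label{l:nonempty}
Let $\delta_*$ satisfy \eqref{eq:star}. There is $\rho>0$ with the following property. If $(\eta,\theta)\in\mathcal I$, $|\eta-\delta_*|<\rho$ and $|\theta-\delta_*^\flat|<\rho$, then every dimension vector in $\R_{>0}\eta$ admits a $\theta$-stable representation. In particular, $h(\eta,\theta)\ge0$.
\end{lemma}
\begin{proof}
The representations of dimension $d$ having a subrepresentation of dimension $u$ form a closed subset of codimension at least $-\lge u,d-u\rge$. So if none is stable, there is $0<u<d$ with $\theta(u)\ge0$ and $\lge u,d-u\rge\ge0$.

Write $\delta=\delta_*$. If the lemma fails, there are nonzero real vectors $u_n,w_n\ge0$ and parameters $\theta_n\to\delta^\flat$ with
\[
u_n+w_n\to\delta,\qquad\lge u_n,w_n\rge\ge0,\qquad\theta_n(u_n)\ge0\ge\theta_n(w_n).
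\]
Pass to a subsequence along which $u_n/|u_n|\to u$ and $w_n/|w_n|\to w$, and $\delta=au+bw$ with $a,b\ge0$. In the limit, $b\{w,u\}\ge0$ and $a\{w,u\}\ge0$. Hence
\begin{equation}\label{eq:uw}
\lge w,u\rge\ge\lge u,w\rge\ge0 .
\end{equation}

Suppose $a,b>0$, and write $au_i=p_i\delta_i$ with $0\le p_i\le1$. As in \cite[Lemma 3.2]{Zve}, we have
\[
ab\,(u,w)=\sum_i\delta_ip_i(1-p_i)(\delta,e_i)-\sum_{i\to j}\delta_i\delta_j(p_i-p_j)^2 .
\]
By \eqref{eq:uw} and \eqref{eq:star}, both sums vanish. The second makes $p_i$ a constant in $(0,1)$. Then the first is negative, because some vertex is not a sink. This is a contradiction.

Suppose $a=0$, so that $w$ is proportional to $\delta$. By \eqref{eq:uw} and \eqref{eq:star}, $u$ is supported on sinks and $\lge u,\delta\rge=0$. But for such $u$ we have $\lge u,\delta\rge=\sum u_i\delta_i>0$. The case $b=0$ is the same with $w$ in place of $u$.
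\end{proof}

Given $\delta_*$, we call $(\eta,\theta)\in\mathcal I$ {\bfseries near-canonical} if $|\eta-\delta_*|<\rho$ and some positive multiple of $\theta$ is within $\rho$ of $\delta_*^\flat$. We shrink $\rho$ so that all vectors within $\rho$ of $\delta_*$ are positive, and so that near-canonical pairs satisfy $\theta\notin\R_{\le0}\eta^\flat$.

\begin{proposition}\label{p:super}
Let $|Q_0|\ge3$, let $(\delta,\theta),(\eta,\theta)\in\mathcal I$, and put $\gamma=\delta+\eta$. If $\theta\notin\R_{\le0}\gamma^\flat$, then
\[
h(\gamma,\theta)\ge h'(\delta,\theta)+h(\eta,\theta).
\]
\end{proposition}
\begin{proof}
Let $(t_n,\Gamma_n,\theta_n)$ be a test sequence for $(\gamma,\theta)$ with $\theta_n$ very general. We may assume that $t_n^{-1}\log\Omega(\Gamma_n,\theta_n)$ has a limit $L\in[-\infty,\infty]$.

First suppose that $\theta$ and $\gamma^\flat$ are linearly independent. For small $s>0$ put $\theta'=\theta-s\gamma^\flat$. Choose $\delta'\in\theta'^\perp$ with $\{\gamma,\delta'\}\ne0$, in such a way that $\delta'\to\delta$ as $s\to0$. Choose indivisible $d_n$ with $d_n/t_n\to\delta'$. The parameter $\theta_n-s_n\Gamma_n^\flat/t_n$ vanishes on $d_n$ for
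\[
s_n=\frac{t_n\theta_n(d_n)}{\{\Gamma_n,d_n\}}\longrightarrow\frac{\theta(\delta')}{\{\gamma,\delta'\}}=s>0 .
\]
Corollary \ref{c:mono}(i), and Proposition \ref{p:wall} with $k=1$ at this parameter, give
\[
\Omega(\Gamma_n,\theta_n)\ge\Omega_+(\Gamma_n)\ge\Omega_-(d_n)\,\Omega_-(\Gamma_n-d_n).
\]
Thus $L\ge h'(\delta',\theta')+h(\gamma-\delta',\theta')$. Let $s\to0$ and use lower semicontinuity.

In the remaining case we may rescale so that $\theta=\gamma^\flat$. Write $\theta_n=a_n\Gamma_n^\flat/t_n+\psi_n$, with $\psi_n$ orthogonal to $\Gamma_n^\flat$ for a Euclidean inner product. Then $a_n\to1$ and $\psi_n\to0$. Moreover $\psi_n\ne0$, since $\theta_n$ is very general and $|Q_0|\ge3$. Fix a small general $\beta>0$, so that all the parameters
\[
\theta_n'=\Gamma_n^\flat/t_n+\beta\psi_n/|\psi_n|
\]
are generic. For large $n$, a positive multiple of $\theta_n$ lies in $\theta_n'+\R_{>0}\Gamma_n^\flat$. So $L\ge h(\gamma,\theta')$ for a limit point $\theta'$ of the $\theta'_n$. This $\theta'$ is independent of $\gamma^\flat$ and lies at distance $\beta$ from $\theta$. Apply the first case to $\theta'$ and a vector $\delta'=\delta+O(\beta)$ in $\theta'^\perp$, and let $\beta\to0$.
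\end{proof}

\begin{corollary}\label{c:turn}
Let $|Q_0|\ge3$ and let $(\gamma,\theta)$ be near-canonical.
\begin{itemize}
\item[(i)] We have $h(\gamma,\theta)=h'(\gamma,\theta)$.
\item[(ii)] If $\gamma'\in\theta^\perp$ and $|\gamma'-\delta_*|<\rho/2$, then $\big(1+4|\gamma-\gamma'|/\rho\big)\,h(\gamma',\theta)\ge h(\gamma,\theta)$.
\end{itemize}
\end{corollary}
\begin{proof}
Taking both summands equal to $\gamma$ gives $2h\ge h'+h$. Since $h(\gamma,\theta)$ is finite, this proves (i).

For (ii), assume $\kappa=4|\gamma-\gamma'|/\rho>0$. Then $(1+\kappa)\gamma'=\gamma+\kappa\eta$ with $\eta=\gamma'+(\gamma'-\gamma)/\kappa$. The pair $(\eta,\theta)$ is near-canonical, so $h(\eta,\theta)\ge0$.
\end{proof}

We now show that a single moduli space gives a lower bound for $h$.

\begin{proposition}\label{p:absorb}
Let $d^1,\dots,d^l\in\theta^\perp$ be pairwise non-proportional dimension vectors with $\{d^i,d^j\}=0$. Suppose that, for each $i$, we have $\Omega(d^i,\theta')\ge\omega>0$ for all $d^i$-generic $\theta'$ near $\theta$.

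Let $(\eta,\theta)\in\mathcal I$ satisfy $h(\eta,\theta)\ge0$ and $\omega|\{\eta,d^i\}|>1$ for all $i$. Put $\gamma=\eta+\sum d^i$. Then for every $s>0$,
\[
h(\gamma,\theta+s\gamma^\flat)\ge\sum_i\log\big(\omega\,|\{\eta,d^i\}|\big).
\]
\end{proposition}
\begin{proof}
Let $(t_n,\Gamma_n,\theta_n)$ be a test sequence with $\theta_n$ very general. Put $k=\lfloor t_n\rfloor$ and $\eta_n=\Gamma_n-k\sum d^i$, so that $\eta_n/t_n\to\eta$.

Starting from $\theta_n$, move the parameter with velocity $-\Gamma^\flat/t_n$, where initially $\Gamma=\Gamma_n$. When it reaches a hyperplane $(d^i)^\perp$ not yet used, replace $\Gamma$ by $\Gamma-kd^i$ and continue. Just after each replacement, perturb the parameter by an arbitrarily small amount to make it very general for the new $\Gamma$.

Since $\{d^i,d^j\}=0$, the value of the parameter on $d^i$ changes at the constant rate $-\{\eta_n,d^i\}/t_n$ throughout. Its initial value tends to $s\{\eta,d^i\}$. So every hyperplane is reached at a time tending to $s$, and hence at a point tending to $\theta$. No two are reached simultaneously: the lattice at a crossing has rank two and a nonzero skew form, so it cannot contain two of the $d^i$.

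Apply Corollary \ref{c:mono}(i) between the crossings and Proposition \ref{p:wall} at them. We get $\eta_n$-generic parameters $\theta_n'\to\theta$ with
\[
\Omega(\Gamma_n,\theta_n)\ge\Omega(\eta_n,\theta_n')\prod_i\Big(\frac{\omega\,|\{\eta_n,d^i\}|}{k}\Big)^k
\]
for large $n$. Here we used $\binom Mk\ge(M/k)^k$ for $M\ge k$. Take logarithms and divide by $t_n$.
\end{proof}

Below, $t$ is the total size of the given dimension vectors, and $C$ denotes constants independent of them. A rational vector has {\bfseries polynomial height} if its numerators and denominators are at most $t^C$.

Consider a nonempty bounded set in a space of fixed dimension, defined by finitely many linear equations and strict linear inequalities of polynomial height. Such a set contains a point of polynomial height. Indeed, the vertices of its closure have polynomial height by Cramer's rule, and we can take the barycenter of a maximal affinely independent set of vertices. We may also impose that some linear forms be nonzero, by choosing their signs.

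\begin{corollary}\label{c:seed}
Let $\delta_*$ satisfy \eqref{eq:star}, with $|\delta_*|=1$. Let $d^i,\theta,\omega$ be as in the first paragraph of Proposition \ref{p:absorb}. Suppose that $t=\sum|d^i|$ is large and that $\delta_0=t^{-1}\sum d^i$ is close to $\delta_*$. Suppose also that $\theta$ has polynomial height, is linearly independent of each $(d^i)^\flat$, and satisfies $|\theta-\delta_0^\flat|<t^{-2}$.

Then for every $\beta\ge1$ there is $\gamma\in\theta^\perp$ with $|\gamma-\delta_0|<t^{-2}$ and
\[
h(\gamma,\theta+s\gamma^\flat)\ge\frac{l\,\log(\beta\omega t^{-C})}{t+\beta}\qquad\text{for all }s>0 .
\]
\end{corollary}
\begin{proof}
We have $\delta_0\in\theta^\perp$, and no $(d^i)^\flat$ vanishes on $\theta^\perp$. So there is $\eta_0\in\theta^\perp$ of polynomial height with $|\eta_0-\delta_0|<t^{-2}$ and $\{\eta_0,d^i\}\ne0$ for all $i$. Then $|\{\eta_0,d^i\}|\ge t^{-C}$. Put $\gamma=(\beta\eta_0+t\delta_0)/(\beta+t)$. If $\beta\omega t^{-C}>1$, apply Proposition \ref{p:absorb} to $\eta=\beta\eta_0$. Otherwise the claim follows from Lemma \ref{l:nonempty} and \eqref{eq:flow}.
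\end{proof}

\section{Growth for Indivisible Dimension Vectors}\label{s:ind}

Let $Q$ be as in Theorem \ref{t:main}, and let $\delta_*$ satisfy \eqref{eq:star} with $|\delta_*|=1$.

\begin{lemma}
There is a connected cyclic cover $P$ of $Q$, with $l\le2$ sheets, whose skew form has rank at least four.
\end{lemma}
\begin{proof}
If the underlying graph is a tree, it has two disjoint edges. The Pfaffian on their four endpoints is $\pm1$, and we take $P=Q$.

Otherwise choose an arrow $\alpha$ lying on a cycle of the graph. Take $l=2$, with weight $1$ on $\alpha$ and $0$ elsewhere. This cover is connected. Its invariant and anti-invariant vectors are orthogonal for the skew form. On the former, the form is a nonzero multiple of that of $Q$. On the latter, it is the same form with the sign of the contribution of $\alpha$ reversed. This is nonzero unless $Q=K_2$, and for $K_2$ no vector satisfies \eqref{eq:star}.
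\end{proof}

We fix such a cover and apply Section \ref{s:h} to $P$ and $\tilde\delta_*$. The next lemma is the main step. It is a polygonal version of the ball--box estimate of sub-Riemannian geometry \cite{Mon}.

\begin{lemma}\label{l:steer}
There are $C,\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, and let $\delta_0,\delta_1$ be invariant vectors with $|\delta_0-\tilde\delta_*|\le\eps_0$. Let $(\gamma_0,\theta_0)\in\mathcal I$, and let $w$ be a vector such that $\theta_0-w^\flat$ is invariant. Assume that
\[
|\delta_1-\delta_0|,\quad|\gamma_0-\delta_0|,\quad|\theta_0-\delta_0^\flat|,\quad|w|\ \le\ \eps .
\]
Then there is an invariant $\theta'\in\delta_1^\perp$ with $|\theta'-\delta_0^\flat|\le C\sqrt\eps$ and
\[
(1+C\sqrt\eps)\,h_P(\delta_1,\theta')\ge h_P(\gamma_0,\theta_0).
\]
\end{lemma}
\begin{proof}
The skew form has rank at least two on the kernel of $\delta_0^\flat$. So we can choose vectors $u,v$ and an invariant vector $\zeta$ with
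\[
\{\delta_0,u\}=\{\delta_0,v\}=0,\qquad\{u,v\}=1,\qquad\{\delta_0,\zeta\}=1 .
\]
They can be taken bounded, uniformly for $\delta_0$ near $\tilde\delta_*$.

Let $\lambda=L\sqrt\eps$, where $L\ge1$ will be chosen below. For $\tau\in[-1,1]$ put
\[
u_1=\lambda u,\qquad u_2=\tau\lambda v,\qquad u_3=-u_1-u_2-w .
\]
For $j=1,2,3$ define
\[
\gamma_j=\delta_0+u_j+c_j\zeta,\qquad\theta_j=\theta_{j-1}+\gamma_j^\flat,
\]
where $c_j$ is determined by $\theta_{j-1}(\gamma_j)=0$. Inductively, $\theta_{j-1}(\zeta)=j+O(\lambda)$. So for small $\lambda$ the $c_j$ are well defined and continuous in $\tau$.

Write $\equiv$ for equality up to $O(\eps+\lambda^3)$, with constants independent of $L$. The three defining equations give
\[
c_1\equiv0,\qquad 2c_2+\tau\lambda^2\equiv0,\qquad 3c_3-c_2\equiv0 .
\]
The functional
\[
\theta_3=(\theta_0-w^\flat)+3\delta_0^\flat+(c_1+c_2+c_3)\zeta^\flat
\]
is invariant, and
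\[
\theta_3(\delta_1)\equiv-(c_1+c_2+c_3)\equiv\tfrac23\,\tau L^2\eps .
\]
Choose $L$ large and then $\eps_0$ small. Then $\theta_3(\delta_1)$ has opposite signs at $\tau=\pm1$, so it vanishes for some $\tau$. For this $\tau$ we have a chain in $\mathcal I$,
\[
(\gamma_0,\theta_0),\ (\gamma_1,\theta_0),\ (\gamma_1,\theta_1),\ (\gamma_2,\theta_1),\ (\gamma_2,\theta_2),\ (\gamma_3,\theta_2),\ (\gamma_3,\theta_3),\ (\delta_1,\theta_3).
\]
Here $\gamma_j=\delta_0+O(\lambda)$ and $\theta_j/(j+1)=\delta_0^\flat+O(\lambda)$, so all the pairs are near-canonical. By \eqref{eq:flow}, the three changes of parameter do not decrease $h_P$. By Corollary \ref{c:turn}(ii), each of the four changes of vector divides it by at most $1+O(\lambda)$. Take $\theta'=\theta_3/4$.
\end{proof}

\begin{proposition}\label{p:key}
There are a constant $C$ and a neighborhood $U$ of $\delta_*$ in the simplex $|\delta|=1$ with the following property. Let $d$ be indivisible with $|d|\ge C$ and $d/|d|\in U$. Let $\delta\in U$ and $\beta\ge1$. Then there is a near-canonical pair $(\delta,\theta')$ with
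\[
h'_Q(\delta,\theta')\ge\frac{\log\big(\beta\,\Omega(d)\,|d|^{-C}\big)}{(|d|+\beta)(1+C\sqrt\eps)},\qquad\text{where }\ \eps=\Big|\delta-\frac d{|d|}\Big|+|d|^{-2}.
\]
\end{proposition}
\begin{proof}
By Lemma \ref{l:nonempty}, $\Omega(d)\ge1$. Put $t=l|d|$ and $\delta_0=\tilde d/|d|$. Choose a $d$-generic $\theta$ with $|\theta-d^\flat/t|<t^{-2}$. Then $|\tilde\theta-\delta_0^\flat|<t^{-2}$, and $\Omega(d,\theta)=\Omega(d)$ by Corollary \ref{c:mono}(ii). The vector $d$ has polynomially many lifts to $P$. So by Lemma \ref{l:cover}, one of them, say $d^1$, satisfies
\[
\omega:=\Omega_P(d^1,\tilde\theta)\ge\Omega(d)\,t^{-C}.
\]

If $l=2$, let $d^2$ be the image of $d^1$ under the deck involution. Then $\Omega_P(d^2,\tilde\theta)=\omega$. Since $d$ is indivisible, $d^2\ne d^1$, so the two are not proportional. The involution preserves the skew form and exchanges them, so $\{d^1,d^2\}=0$. For either value of $l$ we have $\sum d^i=t\delta_0$. Each $d^i$ has connected support, so $(d^i)^\flat\ne0$.

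The functionals $w^\flat$ vanishing on all the $d^i$ form a space of dimension at least two. Hence we can choose $w$ so that $\theta_*=\tilde\theta+w^\flat$ has the following properties:
\begin{itemize}
\item for each $i$, it lies in the same chamber of $(d^i)^\perp$ as $\tilde\theta$ and is linearly independent of $(d^i)^\flat$;
\item $\theta_*-w^\flat$ is invariant, $|w|<t^{-2}$ and $|\theta_*-\delta_0^\flat|<t^{-2}$.
\end{itemize}
Linear independence is witnessed by a nonzero $2\times2$ minor. So these are linear conditions on $(\theta_*,w)$, and we may replace this pair by one of polynomial height with the same properties.

Corollary \ref{c:seed} now gives $\gamma_0$ with $|\gamma_0-\delta_0|<t^{-2}$ such that, for $\theta_0=\theta_*+t^{-2}\gamma_0^\flat$,
\[
h_P(\gamma_0,\theta_0)\ge\frac{l\,\log(\beta\,\Omega(d)\,t^{-C})}{t+\beta}.
\]
Apply Lemma \ref{l:steer} with $\delta_1=\tilde\delta$, with $w+t^{-2}\gamma_0$ in place of $w$, and with a constant multiple of $\eps$. It yields an invariant parameter, which we write as $\tilde\theta'$ with $\theta'\in\delta^\perp$. The pair $(\delta,\theta')$ is near-canonical if $U$ is small and $|d|$ is large.

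Finally, an indivisible test sequence for $(\delta,\theta')$ lifts to a test sequence for $(\tilde\delta,\tilde\theta')$. So $h'_Q(\delta,\theta')\ge h_P(\tilde\delta,\tilde\theta')$ by Lemma \ref{l:cover}. This proves the inequality when its right side is positive. Otherwise it follows from Lemma \ref{l:nonempty}.
\end{proof}

\begin{theorem}\label{t:ind}
Theorem \ref{t:main} holds for indivisible $d$.
\end{theorem}
\begin{proof}
For $\delta\in U$, let $S_-(\delta)$ and $S_+(\delta)$ be the lower and upper limits of $|d|^{-1}\log\Omega(d)$ over indivisible $d$, as $|d|\to\infty$ and $d/|d|\to\delta$. Then $h'_Q(\delta,\theta')\le S_-(\delta)$ for every $\theta'$, and $S_+$ is bounded by \eqref{eq:kirwan}.

Proposition \ref{p:key}, with fixed $d$ and large $\beta$, shows that $S_-(\delta)>0$. With $\beta=1$, and using \eqref{eq:kirwan}, it gives
\begin{equation}\label{eq:key}
S_-(\delta)\ \ge\ h'_Q(\delta,\theta')\ \ge\ \frac{\log\Omega(d)-C\log|d|}{|d|}-C\Big|\delta-\frac d{|d|}\Big|^{1/2}.
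\end{equation}
Letting $d$ tend to infinity in the direction $\delta'\in U$, we obtain
\[
S_-(\delta)\ge S_+(\delta')-C|\delta-\delta'|^{1/2}.
\]
Thus $S_-=S_+=:S$ on $U$, and $S$ is H\"older continuous with exponent $1/2$. The convergence is uniform on compact sets, because it holds along every sequence of convergent directions and $S$ is continuous. Taking $\delta=d/|d|$ in \eqref{eq:key} gives the upper bound with logarithmic error.

Let $\mathcal C$ be the union, over all $\delta_*$, of the cones over the sets $U$, and extend $S$ by homogeneity.
\end{proof}

\section{Removing the Indivisibility Condition}\label{s:div}

We now complete the proof of Theorem \ref{t:main}, shrinking the neighborhoods $U$ when necessary.

\begin{proposition}\label{p:three}
Theorem \ref{t:main} holds if $|Q_0|\ge3$.
\end{proposition}
\begin{proof}
By \eqref{eq:key}, there are near-canonical pairs $(\delta,\theta')$ with $h'(\delta,\theta')$ arbitrarily close to $S(\delta)$. By Corollary \ref{c:turn}(i), the same holds for $h$. This is the lower bound for all $d$.

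For the upper bound let $t=|d|$. Since $\dim d^\perp\ge2$, there is a $d$-generic $\theta$ of polynomial height that is independent of $d^\flat$ and within $t^{-2}$ of $d^\flat/t$. Corollary \ref{c:seed}, with $l=\beta=1$ and $\omega=\Omega(d)$, gives
\[
\frac{\log\Omega(d)-C\log t}{t+1}\le h(\gamma,\theta+\gamma^\flat)\le S(\gamma)\le S(d/t)+C/t .\qedhere
\]
\end{proof}

For two vertices we use framed moduli spaces. Let $\theta$ be as in Theorem \ref{t:MR} and let $i$ be a vertex. Consider the pairs consisting of a $\theta$-semistable representation $V$ and a vector in $V_i$ that lies in no proper subrepresentation with dimension in $\theta^\perp$. They form smooth moduli spaces, for a quiver with an extra vertex of dimension one \cite{ER}. Let $Z_i$ be the generating series of their Euler characteristics. By \cite{ER,Rei10}, it is the value at $q^{1/2}=1$ of $\A^\theta|_{x^d\mapsto q^{d_i}x^d}/\A^\theta$. Thus each factor $\E_0$ or $\E_1$ of $\A^\theta$ contributes to $Z_i$ a factor
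\begin{equation}\label{eq:Z}
(1+x^d)^{d_i}\qquad\text{or}\qquad(1-x^d)^{-d_i}.
\end{equation}

\begin{proposition}
Theorem \ref{t:main} holds for $Q=K_m$.
\end{proposition}
\begin{proof}
We may assume $m\ge3$. Give the arrows the weights $1,\dots,m$, and let $P$ be the $m$-fold cyclic cover. It is the complete bipartite quiver with $m$ sources and $m$ sinks, and $\{e,e'\}_P=\frac1m\{\pi e,\pi e'\}$. So all lifts $e$ of $d$ have the same canonical parameter, and the skew form vanishes on its kernel. By Lemma \ref{l:sym} and Corollary \ref{c:mono}(ii), $\Omega_P(e,e^\flat)=\Omega_P(e)$. Put
\[
\Sigma(d)=\frac1m\sum_{\pi e=d}\Omega_P(e).
\]

Proposition \ref{p:three}, applied to a lift at bounded distance from $\tilde d$, gives $\log\Sigma(d)\ge S_P(\tilde d)-o(|d|)$.

Conversely, let $e$ be any lift with $\Omega_P(e)>0$, and let $d^1,\dots,d^l$ be its orbit under $\Z/m$. These vectors are pairwise non-proportional and skew-orthogonal, and their sum is $l\tilde d$. The functionals vanishing on all of them form a space of dimension at least $m$, which contains $e^\flat$. In this space choose $\theta$ of polynomial height, independent of $e^\flat$ and within $(l|d|)^{-2}$ of $e^\flat/|d|$. By Corollary \ref{c:mono}(ii), we can take $\omega=\Omega_P(e)$ in Corollary \ref{c:seed}. As in the previous proof, this gives $\log\Omega_P(e)\le S_P(\tilde d)+C\log|d|$. Hence, with a larger $C$,
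\[
\Sigma(d)\le M(d):=|d|^Ce^{S_P(\tilde d)}.
\]

Lemma \ref{l:cover}, applied to the framed quiver, shows that the series $Z_1$ of $K_m$ is obtained from the series $Z_i$ of $P$, for any source $i$, by substituting $x^e\mapsto x^{\pi e}$. Take logarithms using \eqref{eq:Z}, and average over the sources. Comparing the coefficients of $x^d$ gives
\[
|\Omega(d)-\Sigma(d)|\le\sum_{j\ge2,\ j\mid d}j^{-2}\big(\Omega(d/j)+\Sigma(d/j)\big).
\]
Since $\sum_{j\ge2}j^{-2}<2/3$, induction gives $\Omega(d)\le5M(d)$. The difference above is then at most $4|d|^Ce^{S_P(\tilde d)/2}$, which is negligible because $S_P>0$. The theorem follows, with $S(d)=S_P(\tilde d)$.
\end{proof}

\begin{remark}
The skew form of a star has rank at most two, and a star has no connected proper cover. Our argument therefore does not apply to stars, although we expect Theorem \ref{t:main} to hold for them. We do not know whether the exponent $1/2$ is optimal.
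\end{remark}

\section{Growth for Kronecker Moduli Spaces}\label{s:kron}

Let $Q=K_m$ with $m\ge3$. Condition \eqref{eq:star} for $(a,b)$ reads $2/m<b/a\le m/2$.

\begin{proof}[Proof of Theorem \ref{t:douglas}(i) and (ii)]
Duality and reflection identify the moduli spaces for $(a,b)$, $(b,a)$ and $(a,ma-b)$, together with their stable loci \cite{Dre}. These two involutions generate an infinite dihedral group preserving $\lge d,d\rge$. It acts on the cone $m_-<b/a<m_+$ with fundamental domain $1\le b/a\le m/2$.

Theorem \ref{t:main} applies uniformly on this domain. Extend $S$ from it by invariance, and put $f(r)=S(1,r)$. Then $f$ is positive and locally H\"older continuous with exponent $1/2$. The ratio $S(d)/\sqrt{-\lge d,d\rge}$ is invariant and bounded, so $f$ tends to zero at $m_\pm$.

Let $d'$ be the representative of $d$ in the fundamental domain. It is reached by steps that do not increase $|d|$, and $\Omega(d')\ge1$ by Lemma \ref{l:nonempty}. For every $\eps>0$ we therefore have
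\[
|\log\Omega(d)-S(d)|=|\log\Omega(d')-S(d')|\le\eps|d'|+C_\eps\le\eps|d|+C_\eps .\qedhere
\]
\end{proof}

Fix an indivisible $\gamma=(a,b)$ with $m_-<b/a<m_+$. Write $x,y$ for the variables of the two vertices and $z=x^ay^b$. Let $Z\in\Q[[z]]$ be the series $Z_2$ for $\theta=\gamma^\flat$. By \eqref{eq:Z}, its coefficient of $z^k$ is at least $\Omega(k\gamma)$, and its product expansion converges for $|z|<e^{-S(\gamma)}$. So its radius of convergence is exactly $e^{-S(\gamma)}$.

Algebraicity of such series goes back to Kontsevich and Soibelman; see \cite{KS,Mai}. We include a proof in the form that we need. Give $x$ weight $b$ and $y$ weight $-a$. Say that $F\in\Q[[x,y]]$ with constant term $1$ is of {\bfseries positive type} if all monomials of $F-1$ have positive weight. Define {\bfseries nonpositive type} similarly. Taking logarithms shows that every series with constant term $1$ is uniquely a product of one series of each type.

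\begin{proposition}\label{p:alg}
The system
\begin{equation}\label{eq:system}
AA'=1+xB^m,\qquad BB'=1+yA^m
\end{equation}
has a unique solution with $A,B'$ of positive type and $A',B$ of nonpositive type. The weight zero part of $B$ is $Z$, and $Z$ is algebraic over $\Q(z)$.
\end{proposition}
\begin{proof}
Existence and uniqueness follow by induction on the total degree.

By \eqref{eq:HN} we have $\E_0(y)\E_0(x)=\A_>\A^\theta\A_<$, where the outer factors collect the positive and the negative weights. Conjugate by these series and set $q^{1/2}=1$. As in \cite{Rei10}, we get automorphisms of $\Q[[x,y]]$ with $T_yT_x=T_>T_0T_<$. Here $T_x$ fixes $x$, $T_y$ fixes $y$, and
\[
T_y(x)=x(1+y)^m,\qquad T_x(y)=y(1+x)^{-m},\qquad T_0(x)=xZ^m .
\]
Let $X_+,Y_+$ be the images of $x,y$ under $T_>^{-1}$, and let $X_-,Y_-$ be their images under $T_0T_<$. Then $X_+/x$ and $Y_+/y$ are of positive type, while $X_-/x$ and $Y_-/y$ are of nonpositive type. Applying $T_>^{-1}T_y=T_0T_<T_x^{-1}$ to $x$ and $y$ gives
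\[
X_-=X_+(1+Y_+)^m,\qquad Y_+=Y_-(1+X_-)^m .
\]
Factor $1+X_-=AA'$ and $1+Y_+=BB'$ according to type. Uniqueness of such factorizations gives $X_-=xB^m$ and $Y_+=yA^m$, which is \eqref{eq:system}. The weight zero part of $X_-/x$ is $Z^m$, so that of $B$ is $Z$.

The formula $A=(1+xB^m)/A'$ shows that the weights of $A$ lie in $[0,b]$. Similarly, those of $B$ lie in $[-a,0]$. It follows that $A'$ and $B'$ also involve only finitely many weights. The series of a given weight form a free $\Q[[z]]$-module of rank one. So \eqref{eq:system} is a finite polynomial system over $\Q[z]$ in finitely many unknown elements of $\Q[[z]]$.

Its Jacobian matrix at the solution is injective. Indeed, a vector in its kernel over $\Q((z))$ may be multiplied by a power of $z$ to give series $\dot A,\dot A',\dot B,\dot B'$ without constant terms. Their parts of lowest total degree satisfy $\dot A+\dot A'=0=\dot B+\dot B'$. The two summands in each equation involve disjoint sets of weights, so all four vanish. Hence the solution is an isolated point, and its coordinates are algebraic over $\Q(z)$.
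\end{proof}

\begin{proof}[Proof of Theorem \ref{t:douglas}(iii)]
The series $Z$ has nonnegative coefficients, so by Pringsheim's theorem it is singular at $z=e^{-S(\gamma)}$. The singular points of a function algebraic over $\Q(z)$ are algebraic numbers, and $S(\gamma)=af(b/a)$.
\end{proof}

\begin{example}
Let $\gamma=(1,1)$. Then $A=1+\alpha x$ and $B=Z(1+\beta y)$ with $\alpha,\beta\in\Q[[z]]$. Put $u=\alpha\beta z$. Evaluating \eqref{eq:system} at the zeros of $A$ and $B$, with $xy=z$, gives $\alpha=Z^m(1-u)^m$ and $\beta=(1-u)^m$. The weight $-1$ part of the second equation gives $Z\beta=1$. Hence
\[
Z=(1-u)^{-m},\qquad z=u(1-u)^{m(m-2)} .
\]
It follows that $f(1)$ equals
\[
K:=(m-1)^2\log\big((m-1)^2\big)-(m^2-2m)\log(m^2-2m),
\]
in agreement with \cite{Rei11,Wei13b}.
\end{example}

Together with the conjecture of Douglas, the formula
\[
f(r)=K\sqrt{\frac{r(m-r)-1}{m-2}}
\]
has been proposed \cite{Rei08,Wei13a}; compare the computations in \cite{CS}. It has the correct symmetries and the correct value at $r=1$. These properties do not determine $f$, because the fundamental domain is a whole interval.

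\begin{corollary}\label{c:formula}
For every $m\ge3$, this formula fails at each rational $r=b/a$ for which $(mab-a^2-b^2)/(m-2)$ is positive and not the square of a rational number. In particular, it fails at $r=(n+1)/n$ for all large $n$.
\end{corollary}
\begin{proof}
The number $e^K$ is rational and greater than $1$. At such $r$ the formula would make $e^{af(r)}$ a power of $e^K$ with an irrational algebraic exponent. By the Gelfond--Schneider theorem this power is transcendental, contradicting Theorem \ref{t:douglas}(iii).

For $(a,b)=(n,n+1)$, multiplying the quantity in the statement by $4(m-2)^2$ gives the integer $\big((m-2)(2n+1)\big)^2-(m^2-4)$. This is not a square for large $n$.
\end{proof}

\end{document}
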